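\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\title{Non-Uniqueness of Entropy Solutions to the Unforced\\
One-Dimensional Compressible Euler Equations\\ with Almost Lipschitz Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Euler equations of gas dynamics on the line have a continuum of
entropy solutions with one and the same datum. The result holds for every
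polytropic gas. The datum and the solutions lie in $C^\vartheta$ for every
$\vartheta<1$ and are arbitrarily close to a constant state. The solutions
contain neither shocks nor vacuum, conserve every entropy, and are uniform limits
of smooth solutions. So neither the uniqueness theory for small total variation
nor the uniqueness of Lipschitz solutions extends to any H\"older class. The proof
is a multiscale relay. Entropy layers that accumulate at a point form a chain of
acoustic cavities, and weak sound waves contained in the datum turn these
cavities, one after another, into parametric amplifiers. We use neither convex
integration nor machine computation.
\end{abstract}

\section{Introduction}

The subject of this paper is the system of gas dynamics on the line:
\begin{equation}
\label{eq:euler}
\begin{gathered}
\partial_t\rho+\partial_x(\rho u)=0,\qquad
\partial_t(\rho u)+\partial_x(\rho u^2+p)=0,\\
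\partial_t\big(\rho e+\tfrac12\rho u^2\big)
+\partial_x\big((\rho e+\tfrac12\rho u^2+p)u\big)=0 .
\end{gathered}
\end{equation}
Here $U=(\rho,u,p)$ collects the density, the velocity and the pressure, and $e$
is the internal energy. The gas is described by its enthalpy $\mathcal H(p,S)$,
where $S$ is the specific entropy. The specific volume is
$v=1/\rho=\mathcal H_p>0$, the temperature is $\mathcal H_S>0$, and
$e=\mathcal H-pv$. We fix a state at rest $U_\circ$, with pressure $p_\circ$ and
entropy $S_\circ$, and assume that $\mathcal H$ is real analytic near
$(p_\circ,S_\circ)$ and that
\begin{equation}
\label{eq:gas}
v_p<0,\qquad v_{pp}\ne0,\qquad v_{pS}\ne0\qquad\text{at }(p_\circ,S_\circ).
\end{equation}
Thus the system is strictly hyperbolic, its acoustic fields are genuinely
nonlinear, and the acoustic impedance depends on the entropy. A polytropic gas,
$v=e^{S/\gamma}p^{-1/\gamma}$ with $\gamma>1$, satisfies Equation~\eqref{eq:gas}
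at every state. An \textit{entropy solution} is a bounded weak solution with
$\partial_t(\rho S)+\partial_x(\rho uS)\ge0$.

For a datum of small total variation, Glimm \cite{Glimm} constructed a global
entropy solution. It depends Lipschitz continuously on the datum in $L^1$
\cite{BLY}, it is the limit of vanishing artificial viscosity \cite{BB}, and it
is the only entropy solution of small total variation \cite{BDL,BG}. Dafermos
\cite{Dafermos} and DiPerna \cite{DiPerna} proved that a Lipschitz solution is
unique among all entropy solutions with values in a compact set of states.
Whether bounded entropy solutions are unique in one dimension when the total
variation is infinite is a basic question of the theory; see the survey
\cite{Bressan}.

In two and three dimensions, convex integration shows that they are not
\cite{DLS,CDK}; for isentropic flow in three dimensions it even gives continuous
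examples \cite{GiriKwon}. These constructions use oscillations in the
incompressible part of the velocity, which is absent on the line. In one
dimension, non-uniqueness is known for a $3\times3$ system designed for the
purpose \cite{BressanShen} and for continuous weak solutions of a class of
$2\times2$ systems \cite{CVY}. For $3\times3$ systems, Joly, M\'etivier and Rauch
\cite{JMR} showed that the resonances described by Majda and Rosales \cite{MR}
can amplify the total variation without bound. To our knowledge, no example of
non-uniqueness of entropy solutions was known for Equation~\eqref{eq:euler}.

We show that uniqueness fails, and that it fails within a power of a logarithm of
the Lipschitz class. Put $\varpi(\ell)=\ell\log^{80}(e^{80}+1/\ell)$, an
increasing function of $\ell>0$.

\begin{theorem}
\label{thm:main}
Assume Equation~\eqref{eq:gas}. There is $L>0$ such that, for every
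$\varepsilon>0$, Equation~\eqref{eq:euler} has pairwise distinct entropy
solutions $U^\lambda$, $\lambda\in[0,1]$, on $[0,1]\times\R$ with the same datum
$(\rho_0,u_0,p_0)$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $U^\lambda=U_\circ$ for $|x|\ge L$, $|U^\lambda-U_\circ|\le\varepsilon$, and
\[
|U^\lambda(t,x)-U^\lambda(t',x')|\le\varepsilon\,\varpi(|t-t'|+|x-x'|).
\]
In particular $U^\lambda\in C^\vartheta([0,1]\times\R)$ for every $\vartheta<1$.
\item $u_0$ and $p_0$ are Lipschitz with constant $\varepsilon$, and $u^\lambda$
and $p^\lambda$ are Lipschitz on $[t,1]\times\R$ for every $t>0$.
\item Each $U^\lambda$ is a uniform limit of smooth solutions of
Equation~\eqref{eq:euler}. Hence it satisfies every entropy balance with equality.
\end{enumerate}
\end{theorem}

By (i), for each $r>1$ the $r$-variation of $U^\lambda(t)$ is finite and as small
as we please. So $r=1$ is the sharp exponent in the uniqueness theory for small
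variation. Since the solutions are constant outside a bounded interval, we may
also extend them periodically and regard them as planar flows. This gives the
following.

\begin{corollary}
In every dimension $d\ge1$, on $\R^d$ and on a torus, the full Euler equations of
a polytropic gas have a datum without vacuum that admits a continuum of
entropy-conserving solutions in $\bigcap_{\vartheta<1}C^\vartheta_{t,x}$.
\end{corollary}

Our construction needs a nonconstant entropy, and it does not decide the question
for isentropic flow. We also make no claim about the vanishing viscosity limit
with a fixed datum.

The starting point is Coiculescu's proof \cite{CoiI,CoiII} of non-uniqueness for
the unforced incompressible Euler equations in the plane with vorticity in every
$L^q$, $q<\infty$; see also \cite{Choi,HQSZ}. There an instability is relayed
through infinitely many vortex rings in a bounded time, and a compactness
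criterion turns solutions with vanishing seeds into a second solution. We keep
this architecture. We fix the size of the seed by a continuity argument, as is
done for the Boltzmann equation in \cite{OpenAI}.

The obstacle in gas dynamics is the formation of shocks. In the plane, smooth
incompressible flows are global, whatever a ring does after it has passed on its
perturbation. In a gas, only the gradients of $u$ and $p$ can amplify a
perturbation, and a free sound wave breaks on the same time scale on which it
amplifies. For entropy of infinite variation, no general theory continues the
solution past that time. So the relay has to run without a single shock.

We describe the construction heuristically. Smooth flow leaves the entropy at rest
in Lagrangian coordinates, so it is a medium that we may design. A weak periodic
layering reflects one narrow band of frequencies, and two such mirrors form a
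cavity. For each large $k$ we build two cavities near the point $k^{-30}$. The
\emph{signal cavity} traps a mode of frequency $\omega_k\approx e^{\sqrt k}$. The
\emph{pump cavity} has frequency $\Omega_k=\omega_k+\omega_{k+1}$ and leaks
slightly to the left. Near the time $1/k$, a sound wave with gradient $O(k^{-6})$
arrives from the left, builds up by resonance to a gradient of order $k^4$ in the
pump cavity, and leaves again as weak as it came. It does not break, because its
harmonics are not trapped. During the time $k^{-4}$ for which it is present, it
couples the amplitudes $a_k$ and $a_{k+1}$ of two trapped modes through the
equations of a parametric amplifier \cite{ABDP},
\[
\dot a_k=g\,\overline{a_{k+1}},\qquad \dot a_{k+1}=g\,\overline{a_k},\qquad
\int g\dd t=6 .
\]
A perturbation stored in cavity $k+1$ is thus passed, enlarged, to cavity $k$. If
it is small at the end, then it is $O(2^{-k})$ at step $k$. This is smaller than
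every power of $1/\omega_k$, so the perturbation does not break either.

Several ingredients have antecedents. Almost Lipschitz coefficients can localize
linear waves \cite{CZ} and destroy uniqueness for linear hyperbolic equations
\cite{CJS}. Our trapped modes are the zero modes of Jackiw and Rebbi \cite{JR},
which are constructed for modulated periodic media in \cite{FLW}. Temple and Young
\cite{TY} showed that a nonconstant entropy can prevent periodic sound waves from
breaking. We do not use the theorems of these papers. The only result that we
quote is the local theory of smooth solutions.

Section~\ref{sec:prelim} rewrites the equations, and Section~\ref{sec:compact}
gives the compactness criterion. Section~\ref{sec:medium} defines the medium and
proves the main linear estimate, Proposition~\ref{prop:bilinear}: a pump exchanges
energy only with its two signal modes. Section~\ref{sec:pumps} constructs the
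pumps. Section~\ref{sec:relay} runs the relay and proves Theorem~\ref{thm:main}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions}

The construction depends on a large integer $k_0$ and on a depth $n\ge k_0$.
Positive constants $C$ and $c$ may depend on the gas, but never on $k_0$, on $n$,
or on a level $k\ge k_0$. We write $o(1)$ for a quantity that tends to $0$ as
$k_0\to\infty$, uniformly in all other parameters, and $O(k^{-\infty})$ for one
that is bounded by $C_Nk^{-N}$ for every $N$. All statements are for sufficiently
large $k_0$. The norm and the inner product of $L^2(\R,\mathrm dy)$ are
$\|\cdot\|$ and $\langle f,g\rangle=\int f\cdot\overline g\dd y$, and
$\hat f(\omega)=\int f(t)e^{-i\omega t}\dd t$.

We fix $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ on
$[-\frac12,\frac12]$. We also fix a smooth nondecreasing $\Xi$ with $\Xi=0$ on
$(-\infty,0]$ and $\Xi=1$ on $[1,\infty)$.

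\subsection{The Acoustic Form of the Equations}

Choose the unit of mass so that $v_p(p_\circ,S_\circ)=-1$. By
Equation~\eqref{eq:gas}, $\alpha=(-v_p(p_\circ,S))^{1/2}$ can replace $S$ as a
variable near $S_\circ$. Put
\[
h=p-p_\circ,\qquad b(h)=-\alpha^{-2}v_p(p_\circ+h,S),\qquad B(h)=\int_0^hb .
\]
The functions $b$ and $B$ are analytic in $(h,\alpha)$. We suppress $\alpha$, and
primes on them are derivatives in $h$. We have $b(0)=1$ for every $\alpha$, and
$b_1:=b'(0)|_{\alpha=1}\ne0$.

A \textit{medium} is a smooth function $\alpha(y)$ that is close to $1$ and equals
$1$ outside a bounded interval. Consider a small smooth solution, compactly
supported in $y$, of
\begin{equation}
\label{eq:hu}
\alpha\,b(h)\,h_t+u_y=0,\qquad u_t+\alpha h_y=0 .
\end{equation}
Define $\mathcal X(t,y)$ by $\mathcal X_y=v/\alpha$ and $\mathcal X=v_\circ y$ for
large negative $y$, where $v_\circ=v(p_\circ,S_\circ)$. Since
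$\partial_t(v/\alpha)=u_y$, we have $\mathcal X_t=u$. In the variable
$x=\mathcal X(t,y)$, the material derivatives of $v$, $u$ and $S$ are therefore
$vu_x$, $-vp_x$ and $0$. So we obtain a smooth solution of
Equation~\eqref{eq:euler}.

We identify $(h,u)$ with $W=(P,V)=(\alpha^{1/2}h,\alpha^{-1/2}u)$ and put
$q=\alpha_y/(2\alpha)$. Equation~\eqref{eq:hu} becomes
\begin{equation}
\label{eq:W}
\partial_t\big(\alpha^{1/2}B(h),V\big)=\A W,\qquad
\A(P,V)=(-V_y-qV,\,-P_y+qP),
\end{equation}
and $\A$ is skew-symmetric. Let $W=(P,V)$ now be the difference of two solutions
$(h^1,u^1)$ and $(h^0,u^0)$, and put
$\beta=\int_0^1b(h^0+\theta(h^1-h^0))\dd\theta-1$. Then
\begin{equation}
\label{eq:diff}
\partial_t\big((1+\beta)P,V\big)=\A W,\qquad
\frac{\mathrm d}{\mathrm dt}\int\big((1+\beta)P^2+V^2\big)\dd y=-\int\beta_tP^2\dd y .
\end{equation}

We use the classical theory of symmetrizable hyperbolic systems (\cite{Kato};
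Theorems~2.1 and~2.2 of \cite{Majda}) in the following form. In a fixed medium, a
small smooth compactly supported datum for Equation~\eqref{eq:hu} has a unique
local smooth solution, with finite speed of propagation. It continues as long as
$(h,u)$ stays small and bounded in $C^1$. Existence on a compact time interval is
an open condition on the datum in $H^4$, and the solution depends continuously in
$C^1$ on the datum.

\subsection{Waves in a Homogeneous Gas}

Our media equal $1$ on $y\le0$. There we use the Riemann invariants
$r=\int_0^h\sqrt b+u$ and $l=\int_0^h\sqrt b-u$. We regard $\sigma=\sqrt{b(h)}$ as
a function of $r+l$ and put $\varsigma=\sigma'/\sqrt\sigma$. With
$\partial_\pm=\partial_y\pm\sigma\partial_t$, Equation~\eqref{eq:hu} reads
$\partial_+r=\partial_-l=0$. Since $\partial_+l=2\sigma l_t$ and
$\partial_-r=-2\sigma r_t$, differentiation gives the identities of Lax
\cite{Lax}:
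\begin{equation}
\label{eq:lax}
\partial_+(\sqrt\sigma\,r_t)=-\varsigma\,(\sqrt\sigma\,r_t)^2,\qquad
\partial_-(\sqrt\sigma\,l_t)=\varsigma\,(\sqrt\sigma\,l_t)^2 .
\end{equation}
So a small gradient at most doubles along a characteristic in $-1\le y\le0$. The
next lemma says that the regularity of a wave that arrives at $y=0$ does not depend
on the regularity of the waves that it has crossed.

\begin{lemma}
\label{lem:crossing}
Consider a small smooth solution on $[t_0,T]\times[-1,0]$ with $\alpha=1$,
$l(t_0,\cdot)=0$, $r(t_0,\cdot)=r_0$ and $|r_0'|$ small. Suppose that the
$\partial_+$-characteristic from $(t_0,y_0)$ reaches the point $(t,0)$, and that
$|l_t(t,0)|\le C$. Put $M=1+\sum_{i=1}^3|r_0^{(i)}(y_0)|$. Then, at $(t,0)$,
\[
\sum_{i=1}^3|\partial_t^ir|\le CM^C(1+|l_{tt}|),\qquad
M\le C\Big(1+\sum_{i=1}^3\big(|\partial_t^ir|+|\partial_t^il|\big)\Big)^C .
\]
\end{lemma}

\begin{proof}
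Write the characteristic as $t=\mathcal T(y_0,y)$ and put
$J=\partial_{y_0}\mathcal T$. Then $J_y=\sigma'(r_t+l_t)J$ and $r_tJ=r_0'$, so
$\partial_y(J/\sqrt\sigma)=\varsigma r_0'$. Also $J=-\sigma(r_0)$ at $y=y_0$. For a
smooth function $F(r,l)$, let $I_F(y_0)=\int_{y_0}^0F\dd y$ be its integral along
the characteristic; it is bounded. The value $\Gamma$ of $J/\sqrt\sigma$ at $y=0$
satisfies
\begin{equation}
\label{eq:Gamma}
\Gamma=-\sqrt{\sigma(r_0)}+r_0'I_\varsigma,\qquad
r_0'=\sqrt\sigma\,\Gamma\,r_t,\qquad
\partial_{y_0}=\sqrt\sigma\,\Gamma\,\partial_t\quad\text{on }y=0 .
\end{equation}
In particular $\Gamma$ is close to $-1$. Put
$\tilde F(r,l)=\int_0^lF_l/(2\sqrt\sigma)\dd l$. Then
$F_l\,l_tJ=(\partial_+\tilde F)J/\sqrt\sigma$, and integration by parts gives
\[
I_F'=-F(r_0,0)+\tilde F\big(r_0,l(t,0)\big)\,\Gamma+r_0'\,I_{F_r-\varsigma\tilde F}.
\]
So derivatives of $I_F$ involve only boundary values and integrals of the same
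type. We get the first bound by differentiating $r_t=r_0'/(\sqrt\sigma\,\Gamma)$
twice. For the second, we solve Equation~\eqref{eq:Gamma} for
$\Gamma=-\sqrt{\sigma(r_0)}/(1-\sqrt\sigma\,r_tI_\varsigma)$ and differentiate
$r_0'=\sqrt\sigma\,\Gamma r_t$ twice.
\end{proof}

\section{Compactness and a Non-Uniqueness Criterion}
\label{sec:compact}

The following is the analogue of the criterion of \cite{CoiI}. It is elementary,
because our approximations are equicontinuous.

\begin{proposition}
\label{prop:criterion}
Let $T,d>0$, let $\varepsilon>0$ be small, and let $t^{(n)}\downarrow0$. For each
$n$, let $W^{n,\lambda}$, $\lambda\in[0,1]$, be smooth solutions of
Equation~\eqref{eq:W} on $[t^{(n)},T]\times\R$ in one medium $\alpha^{(n)}$. Assume
that the functions $(\alpha^{(n)}-1,h^{n,\lambda},u^{n,\lambda})$ vanish outside a
fixed bounded interval of $y$, are bounded by $\varepsilon$, and have the modulus
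of continuity $\varepsilon\varpi$. Assume also that, for every $\lambda$,
\[
\|(W^{n,\lambda}-W^{n,0})(t^{(n)})\|\to0,\qquad
\|(W^{n,\lambda}-W^{n,0})(T)\|=\lambda d .
\]
Then Equation~\eqref{eq:euler} has pairwise distinct entropy solutions $U^\lambda$
on $[0,T]\times\R$ with a common datum. Each is a uniform limit of smooth
solutions, is within $C\varepsilon$ of $U_\circ$, and has the modulus
$C\varepsilon\varpi$.
\end{proposition}

\begin{proof}
A translation in $t$ and a dilation of $(t,y)$, both tending to the identity, map
$[t^{(n)},T]$ to $[0,T]$ and preserve Equation~\eqref{eq:hu}. By the
Arzel\`a-Ascoli theorem, $\alpha^{(n)}$ and $W^{n,0}$ converge uniformly along a
subsequence. For each $\lambda$, a further subsequence of $W^{n,\lambda}$ converges
uniformly to some $W^\lambda$. Then $W^\lambda(0)=W^0(0)$ and
$\|W^\lambda(T)-W^0(T)\|=\lambda d$.

The maps $(t,y)\mapsto(t,\mathcal X(t,y))$ are uniformly bi-Lipschitz and converge
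uniformly. So the associated smooth solutions of Equation~\eqref{eq:euler} converge
uniformly to entropy solutions $U^\lambda$, with a common datum and the stated
bounds. We recover $y$, and hence $W^\lambda$, from $U^\lambda$ by integrating
$\partial_xy=\alpha/v$ from the left. So the $U^\lambda$ are distinct.
\end{proof}

\section{The Medium and Its Linear Waves}
\label{sec:medium}

\subsection{The Medium}

We first choose frequencies $\omega_j\in[e^{\sqrt j},(1+\frac1j)e^{\sqrt j}]$, for
all large $j$, such that
\begin{equation}
\label{eq:dioph}
\Big|\sum_{j\le J}m_j\omega_j\Big|\ge e^{\sqrt J/2}
\end{equation}
whenever the $m_j$ are integers with $|m_j|\le J^3$, at most six of them are
nonzero, and $m_J\ne0$. This can be done by induction on $J$, since the condition
excludes only $O(J^{23})$ intervals of length at most $2e^{\sqrt J/2}$ for
$\omega_J$. Put
\[
\Omega_j=\omega_j+\omega_{j+1},\quad \Delta_j=e^{\sqrt j/8},\quad z_j=j^{-30},\quad
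w_j=z_j-z_{j+1},\quad \xi_j=\frac{y-z_j}{w_j}.
\]

\begin{definition}
\label{def:medium}
A \textbf{cavity} is a pair $(\nu,\kappa)$ of a frequency and a function of $y$.
There are two cavities of each level $j$ with $k_0\le j\le n+1$. The
\textbf{signal cavity} has
\[
\nu=\omega_j,\qquad \kappa=-w_j^{-1}\tanh(\xi_j)\,\chi(j^{-1/4}\xi_j).
\]
The \textbf{pump cavity} has $\nu=\Omega_j$ and $\kappa=\partial_y\log\psi_j$, where
\[
\log\psi_j=-10\,(\log j)\;\Xi\big(1-j(\xi_j+1)\big)-j^2\,\Xi\big(1+j(\xi_j-1)\big).
\]
The medium $\alpha=\alpha^{(n)}$ is given by the sum over all cavities
\[
\log\alpha=\sum\frac{2\kappa(y)}{\nu}\sin(2\nu y),\qquad\text{so that}\qquad
q=\sum\Big(2\kappa\cos(2\nu y)+\frac{\kappa'}\nu\sin(2\nu y)\Big).
\]
\end{definition}

The function $\psi_j$ equals $j^{-10}$ for $\xi_j\le-1$, increases to the value $1$
on $|\xi_j|\le1-\frac1j$, and decreases to the value $e^{-j^2}$ on $\xi_j\ge1$. Put
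\[
K_j=\{|\xi_j|\le1\},\qquad Y_j=\{|\xi_j|\le j^{1/4}\}\subset(0,1).
\]
A cavity of level $j$ is supported in $Y_j$. It satisfies $|\kappa|\le Cj^{34}$, and
each derivative of $\kappa$ is bounded by a power of $j$. Since $w_j\sim30z_j/j$,
the intervals $Y_j$ and $Y_k$ meet only if $|j-k|\le Ck^{1/4}$, and then
$\omega_j/\omega_k=1+o(1)$. The cavities that meet $[0,2z_k]$ have level at least
$k/2$, and $\alpha-1=O(k^{-\infty})$ on that interval.

\begin{lemma}
\label{lem:nonres}
Let $k_0\le k\le n$, and let $\nu$ and $\nu'$ be the frequencies of cavities of
levels $j,j'\ge k/2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For an integer $|m|\le k^2$ we have $|m\Omega_k-\nu|\ge\Delta_j$, unless $m=1$
and $\nu$ belongs to the pump cavity of level $k$.
\item $|\nu-\nu'|>2\Delta_k$ if the two cavities are different.
\item $|\pm\nu\pm\nu'-\Omega_k|>2\Delta_k$, unless both signs are $+$ and
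$\{\nu,\nu'\}=\{\omega_k,\omega_{k+1}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write each expression as an integer combination of the $\omega_i$. Outside the
stated exceptions, some coefficient is nonzero. In (c) this is because the
coefficients can sum to zero only for two signal cavities with both signs $+$. The
largest index with a nonzero coefficient is at least $j-1$ in (a), and at least
$k/2$ in (b) and (c). Now apply Equation~\eqref{eq:dioph}.
\end{proof}

\subsection{Averaging and the Trapped Modes}

For $f=(P,V)$ put $f_\pm=P\pm V$. The equation $(\A-i\omega)f=G$ is equivalent to
\begin{equation}
\label{eq:ode}
f_+'=-i\omega f_++qf_--G_+,\qquad f_-'=i\omega f_-+qf_++G_- .
\end{equation}

\begin{lemma}
\label{lem:average}
Let $\omega\in\R$ and let $Y$ be an interval. Assume that
$|\omega\pm\nu|\ge\Delta_j/2$ for every cavity that meets $Y$, where $j$ is its
level, except possibly for the difference $\omega-\nu_0$ of one cavity
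$(\nu_0,\kappa_0)$. If there is no exception, put $(\nu_0,\kappa_0)=(\omega,0)$. Let
$\mathfrak n$ denote any function that is $O(j^{-\infty})$ on each $Y_j$ and zero
elsewhere. Then there is a function $Q(\omega,y)$ with
\begin{equation}
\label{eq:Q}
Q_y-2i\omega Q=q-\kappa_0e^{2i\nu_0y}+\mathfrak n,\qquad
(1+|\omega|/\Omega_j)\,Q=O(j^{-\infty})\quad\text{on }Y\cap Y_j ,
\end{equation}
and $Q=0$ outside the $Y_j$. If $(\A-i\omega)f=G$ on $Y$, then the
\textbf{envelopes}
\[
g_+=e^{i\nu_0y}(f_+-\overline Qf_-),\qquad g_-=e^{-i\nu_0y}(f_--Qf_+)
\]
satisfy, with $\delta=\omega-\nu_0$,
\begin{equation}
\label{eq:envelope}
g_\pm'=\mp i\delta g_\pm+\kappa_0g_\mp\mp e^{\pm i\nu_0y}G_\pm
+O\big(|\mathfrak n|(|f|+|G|)\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $Q=\sum\kappa\,e^{\pm2i\nu y}/(2i(\pm\nu-\omega))$, summed over both signs and
all cavities that meet $Y$, with the exceptional term omitted. At a point of $Y_j$
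there are $O(j)$ terms. The functions $\kappa$ and $\kappa'$ are bounded by powers
of $j$, and the denominators are at least $c\Delta_j(1+|\omega|/\Omega_j)$. This
gives Equation~\eqref{eq:Q}. Since $Qq$ is also of the form $\mathfrak n$,
Equation~\eqref{eq:envelope} follows by substitution in Equation~\eqref{eq:ode}.
\end{proof}

By Lemma~\ref{lem:nonres}(b), we may apply Lemma~\ref{lem:average} on $Y_j$ with
$\omega=\nu_0=\omega_j$. The \textbf{trapped mode} $\Phi_j$ is the function with
envelopes
\[
g_+=g_-=(2w_j)^{-1/2}\sech(\xi_j)\,\chi(2j^{-1/4}\xi_j),
\]
and $\phi_j$ denotes its first component. These envelopes solve
$g_\pm'=\kappa_0g_\mp$ up to a cutoff error $O(j^{-\infty})$. Hence, in $L^2$,
\begin{equation}
\label{eq:mode}
\begin{gathered}
\A\Phi_j=i\omega_j\Phi_j+O(j^{-\infty}),\\
\Phi_j=(2w_j)^{-1/2}\sech(\xi_j)\,(\cos\omega_jy,\,-i\sin\omega_jy)+O(j^{-\infty}).
\end{gathered}
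\end{equation}
The formula for $Q$ gives $\|\Phi_j\|_{C^2}\le\Omega_j^C$. By
Equation~\eqref{eq:mode} and the Riemann-Lebesgue lemma, three consecutive modes and
their conjugates are orthonormal up to $o(1)$. Both $\Phi_k$ and $\Phi_{k+1}$ are
supported in $Y_k$.

Put $\Psi_k=\mathbf 1_{K_k}\psi_k\cos(\Omega_ky)$. The mean value of
$\cos(\Omega_ky)\cos(\omega_ky)\cos(\omega_{k+1}y)$ is $\frac14$, and
$\xi_{k+1}=\xi_k+1+o(1)$ on $K_k$. Therefore
\begin{equation}
\label{eq:overlap}
\int\Psi_k\phi_k\phi_{k+1}\dd y=c_0+o(1),\qquad
c_0=\frac18\int_{-1}^1\sech(\xi)\sech(\xi+1)\dd\xi>0 .
\end{equation}

The next lemma says that a signal cavity traps nothing but its mode.

\begin{lemma}
\label{lem:band}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for $k\ge C_\epsilon$,
$j\in\{k,k+1\}$, $|\omega-\omega_j|\le\Delta_k$ and $f\in H^1(Y_k)$,
\[
\|f\|_{L^2(K_k)}\le\epsilon\|f\|_{L^2(Y_k)}
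+C_\epsilon\big(w_k\|(\A-i\omega)f\|_{L^2(Y_k)}+|\langle f,\Phi_j\rangle|\big).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $k\to\infty$, $\|f\|_{L^2(K_k)}=1$ and
$\|f\|_{L^2(Y_k)}\le1/\epsilon$, along which the bracket tends to $0$. Multiply the
envelopes of $f$ by $w_j^{1/2}$ and regard them as functions $g_\pm$ of $\xi=\xi_j$.
They are bounded in $L^2$ on intervals that exhaust $\R$, and they do not tend to
$0$ in $L^2(-1,3)$. With $\lambda=w_j(\omega-\omega_j)$ they satisfy
\[
g_\pm'=\mp i\lambda g_\pm-\tanh(\xi)\,g_\mp+o(1)\ \text{ in }L^2_{\rm loc},\qquad
\int(g_++g_-)\sech\xi\dd\xi\to0 .
\]
The functions $e^{\pm i\lambda\xi}g_\pm$ are bounded in $H^1_{\rm loc}$. Along a
subsequence they converge locally uniformly to a nonzero pair in $L^2(\R)$. If
$|\lambda|\to\infty$, this pair is constant by the Riemann-Lebesgue lemma, which is
impossible.

So we may assume that $\lambda$ converges. The limits $\mathsf p$ of $g_++g_-$ and
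$\mathsf v$ of $g_+-g_-$ satisfy
\[
\mathsf p'=-\tanh(\xi)\,\mathsf p-i\lambda\mathsf v,\qquad
\mathsf v'=\tanh(\xi)\,\mathsf v-i\lambda\mathsf p .
\]
It follows that $\mathsf v''=(1-\lambda^2)\mathsf v$, and so $\mathsf v=0$ because
$\mathsf v\in L^2(\R)$. Then $\mathsf p$ is a multiple of $\sech\xi$ that is
orthogonal to $\sech\xi$. So $\mathsf p=0$, a contradiction.
\end{proof}

\subsection{A Bilinear Estimate}

For $k_0\le k\le n$, \textbf{step} $k$ is the time interval $I_k=[t_{k+1},t_k]$,
where $t_k=1/k$. Let $t_k^*$ be its midpoint. On $I_k$ we put
\[
\tau_k=k^{-4},\qquad s=(t-t_k^*)/\tau_k .
\]
When $k$ is fixed we write $\Omega=\Omega_k$ and $\tau=\tau_k$. Let $\beta$ be a real
smooth function with
\begin{equation}
\label{eq:beta-local}
\Omega|\beta|+|\beta_t|+|\beta_y|\le C/\tau\qquad\text{on }I_k\times Y_k .
\end{equation}
We call a smooth $W=(P,V)$ on $I_k\times Y_k$ an \textbf{approximate wave} if, for
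every $t\in I_k$,
\[
\|W\|_{L^2(Y_k)}\le C,\qquad \|W_t+(\beta P_t,0)-\A W\|_{L^2(Y_k)}\le C/\tau .
\]

\begin{proposition}
\label{prop:bilinear}
Let $W=(P,V)$ and $\tilde W=(\tilde P,\tilde V)$ be approximate waves. Assume that
$W$ is real and that $\sup_{I_k}|\langle W,\Phi_j\rangle|=o(1)$ for $j=k,k+1$. Then,
for every fixed $\zeta\in L^1(\R)$,
\[
\int_{K_k}\Big|\int_{I_k}\zeta(s)\,e^{\pm i\Omega t}P\tilde P\,
\frac{\mathrm dt}{\tau}\Big|\dd y=o(1).
\]
\end{proposition}

\begin{proof}
By linearity, conjugation and density, we may assume that $\tilde W$ and $\zeta$ are
real, that the sign is $-$, and that $\zeta\in C_c^\infty(\R)$. Multiply $W$ by
$\tau^{-1/2}\zeta(s)$, and $\tilde W$ by $\tau^{-1/2}$ times a cutoff in $s$ that is
$1$ on $\supp\zeta$. Cut off $\beta$ outside the supports of both, and keep the
names. Now both functions are bounded in $L^2(\R\times Y_k)$, and both solve an
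equation
\[
W_t+(\beta P_t,0)-\A W=F,\qquad \|F\|_{L^2(\R\times Y_k)}\le C/\tau .
\]
We have to show that
\begin{equation}
\label{eq:goal}
\int_{K_k}\int_\R|\hat P(\omega,y)|\,|\hat{\tilde P}(\Omega-\omega,y)|
\dd\omega\dd y=o(1).
\end{equation}
Since $\beta P_t=(\beta P)_t-\beta_tP$, Equation~\eqref{eq:beta-local} gives, for
every $P$ and $y$,
\begin{equation}
\label{eq:betaPt}
\big\|(1+|\omega|/\Omega)^{-1}\widehat{\beta P_t}\big\|_{L^2_\omega}
\le C\tau^{-1}\|P\|_{L^2_t}.
\end{equation}

Let $N\subset[-2\Omega,2\Omega]$ be the set of $\omega$ within $\Delta_k$ of $\pm\nu$
for some cavity that meets $Y_k$. Let $N_*$ be the set of $\omega$ within $\Delta_k$
of $\omega_k$ or $\omega_{k+1}$. By Lemma~\ref{lem:nonres}(c), if $\omega$ and
$\Omega-\omega$ both lie in $N$, then $\omega\in N_*$. So Equation~\eqref{eq:goal}
follows from the Cauchy-Schwarz inequality once we prove
\begin{equation}
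\label{eq:two}
\|\hat W\|_{L^2(N_*\times K_k)}=o(1),\qquad
\|\hat W\|_{L^2(N^c\times K_k)}+\|\hat{\tilde W}\|_{L^2(N^c\times K_k)}=o(1).
\end{equation}
By Equation~\eqref{eq:betaPt}, $(\A-i\omega)\hat W$ is $O(1/\tau)$ in
$L^2(N_*\times Y_k)$. Since $w_k/\tau\to0$, the first claim follows by squaring the
inequality of Lemma~\ref{lem:band} and integrating over $N_*$.

The second claim does not use the orthogonality, so we prove it for $W$. Let $\Pi$ be
the Fourier multiplier $\mathbf 1_N$ in time. Then $(1-\Pi)W$ is real and solves the
same equation, with the source
\[
(1-\Pi)F+\big(\Pi(\beta P_t)-\beta\,\partial_t\Pi P,\ 0\big).
\]
This source is again $O(1/\tau)$ in $L^2$. So we may assume that $\hat W=0$ on $N$.

We now treat $y$ as the evolution variable. Put
$\mathcal E(y)=\int((1+\beta)P^2+V^2)\dd t$ and
$\mathcal R(y)=\tau^{-1}\mathcal E(y)+\tau\|F(\cdot,y)\|_{L^2_t}^2$. The equation gives
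\[
\mathcal E'=2q\int(P^2-V^2)\dd t+O(\mathcal R).
\]
For $\omega\notin N$ let $Q$ be the function of Lemma~\ref{lem:average} on $Y_k$; there
is no exceptional cavity. Put
\[
\mathcal Q(y)=\frac1{2\pi}\int_{N^c}Q\,\hat W_+\overline{\hat W_-}\dd\omega
=O(k^{-\infty})\,\mathcal E(y).
\]
We differentiate with the help of Equations~\eqref{eq:ode} and~\eqref{eq:Q}. The terms
that contain $\widehat{\beta P_t}$ are controlled by Equation~\eqref{eq:betaPt} and the
decay of $Q$ in $\omega$. Since $W_+W_-=P^2-V^2$, we get
\[
\mathcal Q'=q\int(P^2-V^2)\dd t+O(\mathcal R).
\]
Thus $\mathcal E-2\Re\mathcal Q$ is comparable with $\mathcal E$, and its oscillation on
$Y_k$ is at most $C\int_{Y_k}\mathcal R\le C/\tau$. As $\int_{Y_k}\mathcal E\le C$, it
follows that $\mathcal E\le C/|Y_k|+C/\tau$ on $Y_k$. Hence
$\int_{K_k}\mathcal E\le Ck^{-1/4}+Cw_k/\tau=o(1)$, which proves
Equation~\eqref{eq:two}.
\end{proof}

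\section{The Pumps}
\label{sec:pumps}

Put $T=t_{k_0}$ and $\Lambda_*=24/(\pi c_0)$. For a pump strength
$\Lambda\in[0,\Lambda_*]$, define on $I_k\times\R$
\[
\beta_k=-\frac{\Lambda}{\Omega_k\tau_k}\sech(s)\,\Psi_k(y)\sin(\Omega_kt).
\]
We construct a very accurate approximate solution for which $b(h)-1$ is close to
$\beta_k$ during step $k$. We solve from right to left in $y$, which also determines the
sound wave that has to be sent in.

\begin{proposition}
\label{prop:pump}
There is a continuous function $W^{\rm p}$ on $[t_{n+1},T]\times\R$, supported in
$|y|\le2T$, with the following properties. On each side of $y=0$ it is smooth and depends
continuously on $\Lambda$ in $C^\infty$. It vanishes for $\Lambda=0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $I_k\times[0,\infty)$, $W^{\rm p}$ vanishes for $y\ge2z_k$ and near the ends of
$I_k$. It solves Equation~\eqref{eq:W} up to a residual $F^{\rm p}$, and
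\begin{gather*}
|\partial_t^iF^{\rm p}|\le e^{-ck^2},\qquad
|\partial_t^iW^{\rm p}|\le C\Omega^{i-1}/\tau\qquad(0\le i\le3),\\
\Omega|b_1h^{\rm p}-\beta_k|+|\partial_t(b_1h^{\rm p}-\beta_k)|
+|\partial_tW^{\rm p}(t,0)|\le Ck^{-6}.
\end{gather*}
\item On $y\le0$, $W^{\rm p}$ is an exact solution with $C^1$ norm $o(1)$, and
$l^{\rm p}(t_{n+1},\cdot)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Fix $k$ and put $y_*=z_k+2w_k$. Let $\varrho=\psi_k$ on $[z_k,y_*]$ and $\varrho=1$ on
$[0,z_k]$. For $|m|\le k^2$, let $M_m(y,y')$ be the matrix that maps $f(y')$ to $f(y)$ for
the solutions of $\A f=im\Omega f$. We claim that
\begin{equation}
\label{eq:transfer}
|M_m(y,y')|\le Ck^{10}\varrho(y)/\varrho(y')\qquad(0\le y\le y'\le y_*).
\end{equation}
By conjugation we may take $m\ge0$. By Lemma~\ref{lem:nonres}(a), Lemma~\ref{lem:average}
applies on $[0,y_*]$, and $\int_0^{y_*}|\mathfrak n|=O(k^{-\infty})$. For $m\ne1$ there is
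no exceptional cavity, so $|M_m|\le C$. For $m=1$ we have
$\kappa_0=\partial_y\log\psi_k$, so
$|M_1|\le C\exp\int_y^{y'}|\kappa_0|\le Ck^{10}\varrho(y)/\varrho(y')$. This proves the
claim.

Let $\Theta$ be the solution of $\A\Theta=i\Omega\Theta$ whose envelopes both equal
$\psi_k$ at $y_*$. The pair $g_\pm=\psi_k$ solves $g_\pm'=\kappa_0g_\mp$. So Duhamel's
formula and the bound just used give
\begin{equation}
\label{eq:Theta}
\Theta=\psi_k\,(\cos\Omega y,\,-i\sin\Omega y)+O(k^{-\infty})\,\varrho
\qquad\text{on }[0,y_*].
\end{equation}

Put $\epsilon=(\Omega\tau)^{-1}$. We look for a solution $\epsilon\sW(s,\Omega t,y)$,
where $\sW=(\mathsf P,\mathsf V)=\sum_m\sW_m(s,y)e^{im\theta}$. Let
$\mathcal N(P)=\alpha^{1/2}B(\alpha^{-1/2}P)-P$. This function is analytic and $O(P^2)$,
uniformly in $y$. Equation~\eqref{eq:W} becomes
\begin{gather*}
\partial_y\sW=(q\mathsf P,-q\mathsf V)-\Omega\,\partial_\theta(\mathsf V,\mathsf P)
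+\mathcal G(\sW),\\
\mathcal G(\sW)=-\tau^{-1}\partial_s(\mathsf V,\mathsf P)
-\tau^{-1}\big(0,\ (\partial_\theta+\epsilon\partial_s)\,\epsilon^{-2}
\mathcal N(\epsilon\mathsf P)\big).
\end{gather*}
Without $\mathcal G$, the propagator of the mode $m$ is $M_m$. For $0<d\le1$ and functions
holomorphic in $|\Im s|<d$, put
\[
\|\sW\|_d=\sum_me^{d|m|}\sup_{|\Im s|<d,\ 0\le y\le y_*}
e^{|\Re s|}\,\frac{|\sW_m(s,y)|}{\varrho(y)} .
\]
This is an algebra norm, since $\varrho\le1$. By Cauchy's inequality, on bounded sets,
\begin{equation}
\label{eq:CK}
\|\mathcal G(\sW)-\mathcal G(\sW')\|_{d'}\le\frac{C}{\tau(d-d')}\|\sW-\sW'\|_d
\qquad(0<d'<d).
\end{equation}
Put $\sW^0=-\Lambda b_1^{-1}\sech(s)\,\Im(e^{i\theta}\Theta)$, so that $\|\sW^0\|_1\le C$.
For $0\le i<k^2$ define
\[
\sW^{i+1}_m=\sW^0_m-\int_y^{y_*}M_m(y,y')\,\mathcal G(\sW^i)_m(s,y')\dd y'
\quad(|m|\le k^2),
\]
and $\sW_m^{i+1}=0$ for $|m|>k^2$. The iterates are real for real $s$ and $\theta$. Let
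$d_i=1-i/(2k^2)$. By Equations~\eqref{eq:transfer} and~\eqref{eq:CK}, each iteration gains
the factor $Ck^{10}y_*\tau^{-1}k^2\le Ck^{-14}$. By induction,
$\|\sW^i-\sW^{i-1}\|_{d_i}\le C(Ck^{-14})^i$. So the last iterate $\sW$ satisfies
\begin{equation}
\label{eq:close}
\|\sW-\sW^0\|_{1/2}\le Ck^{-14}.
\end{equation}
Its residual comes from the difference of $\mathcal G$ at the last two iterates and from
the modes $|m|>k^2$ of $\mathcal G(\sW)$. Both parts are $O(e^{-ck^2})$ in
$\|\cdot\|_{1/4}$.

On $I_k\times[0,\infty)$ put
\[
W^{\rm p}=\epsilon\,\chi(4s/k^2)\,\big(1-\Xi(\xi_k-1)\big)\,\sW(s,\Omega t,y).
\]
The cutoffs differ from $1$ only where $e^{-|s|}\varrho\le e^{-k^2/8}$, and each time
derivative costs at most $C\Omega$. This gives the first two bounds. The third follows from
Equations~\eqref{eq:Theta} and~\eqref{eq:close}, because $\epsilon\Omega=k^4$ and
$\psi_k\le k^{-10}$ outside $K_k$.

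(b) Extend the trace $W^{\rm p}(\cdot,0)$ by zero to $t\in\R$. It is smooth, compactly
supported in $(t_{n+1},T)$, and $o(1)$ in $C^1$. Solve $\partial_+r=\partial_-l=0$ from this
trace, with $-y$ as the evolution variable. By Equation~\eqref{eq:lax}, the solution is
smooth on $\R\times[-1,0]$ and $o(1)$ in $C^1$. Its characteristics have slopes
$\pm1+o(1)$. So $l^{\rm p}(t_{n+1},\cdot)=0$, and for $t\in[t_{n+1},T]$ the solution
vanishes on $y\le-2T$. For these times we extend it by zero.
\end{proof}

\section{The Relay}
\label{sec:relay}

For $\Lambda\in[0,\Lambda_*]$ and a seed amplitude $\mu\ge0$, let $W^{\Lambda,\mu}$ be the
smooth solution of Equation~\eqref{eq:W} with
\[
W^{\Lambda,\mu}(t_{n+1})=W^{\rm p}(t_{n+1})+\mu\,\Re\Phi_{n+1}.
\]

\begin{definition}
\label{def:control}
The pair $(\Lambda,\mu)$ is \textbf{controlled} if $W^{\Lambda,\mu}$ exists on $[t_{n+1},T]$
and, for every step $k$,
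\[
\Omega_k\,|(h-h^{\rm p},u-u^{\rm p})|+|\nabla_{t,y}(h-h^{\rm p},u-u^{\rm p})|\le1
\qquad\text{on }I_k\times\{y\ne0\}.
\]
\end{definition}

Fix $\Lambda$, and let $\beta$ be the coefficient in Equation~\eqref{eq:diff} for two
functions, possibly equal, each of which is $W^{\rm p}$ or a controlled solution.
Proposition~\ref{prop:pump} and Taylor's formula give $\beta=o(1)$,
Equation~\eqref{eq:beta-local}, and
\begin{equation}
\label{eq:beta}
\begin{aligned}
\beta_t&=-\Lambda\tau^{-1}\sech(s)\,\Psi_k\cos(\Omega t)+O(1)&&\text{on }I_k\times\R,\\
\beta&=\beta_k+O(1/\Omega)&&\text{on }I_k\times Y_k .
\end{aligned}
\end{equation}
For the bound on $\beta_y$ we use the equation for $h^{\rm p}_y$ and the fact that
$\partial_\alpha b=O(|h|)$. In particular $\int_{I_k}\|\beta_t\|_{L^\infty}\dd t\le C$. So the
energy in Equation~\eqref{eq:diff} changes by at most a bounded factor during one step.

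We apply this to $W^{\Lambda,0}-W^{\rm p}$. This difference vanishes at $t_{n+1}$ and solves
Equation~\eqref{eq:diff} up to the residual $F^{\rm p}$. Hence, if $(\Lambda,0)$ is
controlled,
\begin{equation}
\label{eq:unseeded}
\sup_{I_k}\|W^{\Lambda,0}-W^{\rm p}\|\le\sum_{j\ge k}C^{j-k+1}e^{-cj^2}\le2^{-k}.
\end{equation}

\subsection{Amplification}

In this subsection $(\Lambda_*,0)$ and $(\Lambda_*,\mu)$ are controlled, $\mu>0$, and
$W=(P,V)=W^{\Lambda_*,\mu}-W^{\Lambda_*,0}$. Put
\[
E=\int\big((1+\beta)P^2+V^2\big)\dd y,\qquad
a_j=e^{-i\omega_jt}\big\langle((1+\beta)P,V),\Phi_j\big\rangle .
\]

\begin{lemma}
\label{lem:step}
Let the superscripts $-$ and $+$ denote values at $t_{k+1}$ and $t_k$, and normalize $W$ so
that $E^-=1$. Then, up to errors $o(1)$,
\[
a_k^+=a_k^-\cosh6+\overline{a_{k+1}^-}\sinh6,\qquad
a_{k+1}^+=a_{k+1}^-\cosh6+\overline{a_k^-}\sinh6,
\]
and $E-2|a_k|^2-2|a_{k+1}|^2$ has the same value at both times.
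\end{lemma}

\begin{proof}
We have $E\le C$ on $I_k$. Let $j\in\{k,k+1\}$. By Equations~\eqref{eq:diff}
and~\eqref{eq:mode} and the skew-symmetry of $\A$,
$\partial_ta_j=-i\omega_je^{-i\omega_jt}\int\beta P\overline{\phi_j}\dd y+O(k^{-\infty})$.
With Equation~\eqref{eq:beta} we obtain
\begin{equation}
\label{eq:slow}
\begin{aligned}
\partial_sa_j&=\frac{i\omega_j}\Omega\Lambda_*\sech(s)\sin(\Omega t)\,e^{-i\omega_jt}
\int\Psi_kP\,\overline{\phi_j}\dd y+O(\tau),\\
\partial_sE&=\Lambda_*\sech(s)\cos(\Omega t)\int\Psi_kP^2\dd y+O(\tau).
\end{aligned}
\end{equation}
These derivatives are $O(\sech s+\tau)$, and $s$ ranges over an interval of length at most
$k^2=o(1/\tau)$. Extend $a_k$, $a_{k+1}$ and $E$ by constants to $s\in\R$. Every sequence of
such triples with $k_0\to\infty$ then has a subsequence that converges uniformly on $\R$. It
suffices to identify the limit.

Put $W^\parallel=2\Re\sum_{j=k,k+1}a_je^{i\omega_jt}\Phi_j$ and $W^\perp=W-W^\parallel$. We
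have $|\partial_ta_j|\le C/\tau$, and $\omega_j|\beta|\le C/\tau$ on $Y_k$. Hence $W$,
$W^\parallel$, $W^\perp$ and $e^{-i\omega_jt}\overline{\Phi_j}$ are approximate waves.
Moreover $\langle W^\perp,\Phi_j\rangle=o(1)$. Since
$P^2-(P^\parallel)^2=P^\perp(P+P^\parallel)$, Proposition~\ref{prop:bilinear} allows us to
replace $P$ by $P^\parallel$ in Equation~\eqref{eq:slow}, with errors that tend to $0$ as
distributions in $s$.

After this replacement, each term is a uniformly Lipschitz function of $s$ times
$e^{i\lambda t}$, where $\lambda$ is a combination of $\omega_k$ and $\omega_{k+1}$ with
bounded integer coefficients. By Equation~\eqref{eq:dioph}, $\tau|\lambda|\to\infty$ unless
both coefficients vanish. So only the terms with vanishing coefficients survive. By
Equation~\eqref{eq:overlap} and $\omega_j/\Omega\to\frac12$, the limit satisfies
\[
a_k'=g\,\overline{a_{k+1}},\qquad a_{k+1}'=g\,\overline{a_k},\qquad
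E'=8g\,\Re(a_ka_{k+1}),\qquad g=\tfrac14c_0\Lambda_*\sech s .
\]
Here $\int_\R g\dd s=6$, and the lemma follows by integration.
\end{proof}

\begin{proposition}
\label{prop:amplify}
For every step $k$ we have $\sup_{I_k}\|W\|\le C\,2^{k_0-k}\|W(T)\|$.
\end{proposition}

\begin{proof}
We show by descending induction on $k$ that
\begin{equation}
\label{eq:cone}
|a_{k+1}|^2\ge0.24\,E,\qquad |a_k|^2\le0.03\,E\qquad\text{at time }t_{k+1}.
\end{equation}
For $k=n$ we have $W=\mu\Re\Phi_{n+1}$ at that time, so $|a_{n+1}|^2=(\frac12+o(1))E$ and
$|a_n|^2=o(1)E$.

Assume Equation~\eqref{eq:cone} for $k$, and normalize $E^-=1$. Since
$(\sqrt{0.24}-\sqrt{0.03})\sinh6>63$, Lemma~\ref{lem:step} gives
$|a_k^+|,|a_{k+1}^+|\ge60$. The same lemma shows that $|a_k|^2-|a_{k+1}|^2$ and
$E-2|a_k|^2-2|a_{k+1}|^2$ are preserved up to $o(1)$. By Bessel's inequality their moduli are
at most $\frac12+o(1)$ and $1+o(1)$. Thus $\big|E^+-4|a_j^+|^2\big|\le3$ for $j=k,k+1$, and so
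$|a_j^+|^2\ge0.249E^+$. If $k>k_0$, Bessel's inequality for $\Phi_{k-1},\Phi_k,\Phi_{k+1}$ and
their conjugates now gives $|a_{k-1}^+|^2\le0.03E^+$. This closes the induction.

We have also shown that $E(t_k)\ge4E(t_{k+1})$ for every step. Since $E$ changes by a bounded
factor during a step, the proposition follows.
\end{proof}

\subsection{Absence of Shocks}

Gr\"onwall's inequality alone would allow the derivatives of the perturbation to grow faster
than the perturbation itself. Proposition~\ref{prop:bilinear} rules this out. We
differentiate only in time, so that no further derivative falls on the medium.

\begin{proposition}
\label{prop:noshock}
Let $(\Lambda,\mu)$ be controlled and put $D=W^{\Lambda,\mu}-W^{\rm p}$. Assume that
$\sup_{I_k}\|D\|\le C2^{-k}$ for every step $k$. Then the left side of the inequality in
Definition~\ref{def:control} is $o(1)$.
\end{proposition}

\begin{proof}
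Interpolation between the $L^2$ bound and the Lipschitz bound gives
\begin{equation}
\label{eq:sup}
|D|\le C2^{-2k/3}=o(1)/\Omega_k\qquad\text{on }I_k\times\R .
\end{equation}
It remains to estimate the gradient. We start on $y\ge0$. Put $\beta=b(h)-1$ and, for
$m=0,1,2$,
\begin{gather*}
D^m=(P^m,V^m)=\partial_t^mD,\qquad
E_m=\int_0^\infty\big((1+\beta)(P^m)^2+(V^m)^2\big)\dd y,\\
X_m=\sup_{I_k}E_m^{1/2}+\|D^m(\cdot,0)\|_{L^2(I_k)} .
\end{gather*}
Then $X_0\le C2^{-2k/3}$. We prove by descending induction that
\begin{equation}
\label{eq:induct}
E_m(t_k)^{1/2}\le2^{-k/(4+m)}\qquad(m=1,2).
\end{equation}
At $t_{n+1}$ this holds because $W^{\rm p}$ vanishes on $y\ge0$ near that time,
$\mu\le C2^{-n}$ and $\|\Phi_{n+1}\|_{C^2}\le\Omega_n^C$. Assume it at $t_{k+1}$ and put
$\epsilon_m=2^{-k/(4+m)}$, so that $E_m(t_{k+1})^{1/2}\le2^{-1/6}\epsilon_m$.

We first write the energy identity. We have
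$\partial_t^2B(h)=bh_{tt}+b'h_t^2$ and
$\partial_t^3B(h)=bh_{ttt}+3b'h_th_{tt}+b''h_t^3$. Subtracting the same expressions for
$h^{\rm p}$ and using $|h_t-h^{\rm p}_t|\le1$, we get, on $I_k\times[0,\infty)$ and for
$m=0,1,2$,
\begin{equation}
\label{eq:Dm}
\begin{gathered}
\partial_tD^m+\big(\beta\,\partial_tP^m+(m+1)\beta_tP^m,\ 0\big)=\A D^m+G^m,\\
|G^m|\le C|D^m|+\Omega^C\sum_{i<m}|D^i|+|\partial_t^mF^{\rm p}| .
\end{gathered}
\end{equation}
Therefore
\[
\partial_tE_m=-(2m+1)\int_0^\infty\beta_t(P^m)^2\dd y+2\int_0^\infty G^m\cdot D^m\dd y
+2P^mV^m\big|_{y=0}.
\]
At $y=0$ we have $4\sigma P^mV^m=(V^m+\sigma P^m)^2-(V^m-\sigma P^m)^2$. For $m=1,2$, the
function $V^m+\sigma P^m$ equals $\partial_t^m(r-r^{\rm p})$ up to terms of lower order. So
\[
2P^mV^m\le-c|D^m|^2+C|\partial_t^m(r-r^{\rm p})|^2+\Omega^C\sum_{i<m}|D^i|^2
\qquad\text{at }y=0 .
\]

Next we bound the incoming wave $r-r^{\rm p}$. On $y\le0$ the two solutions have the same
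datum, and Lemma~\ref{lem:crossing} applies to both. Let the characteristic of
$W^{\Lambda,\mu}$ from $(t_{n+1},y_0)$ reach $y=0$ at a time $t\in I_k$. All speeds are
$1+o(1)$, so the characteristic of $W^{\rm p}$ from the same point arrives after the time
$t/2$. It thus arrives during a step $k'\le3k$, for which $\Omega_{k'}\le\Omega^C$, or after
$T$, where the trace of $W^{\rm p}$ is zero. The second bound of Lemma~\ref{lem:crossing},
for $W^{\rm p}$, gives $M\le\Omega^C$. The first bound, for $W^{\Lambda,\mu}$, then gives
\[
\|(r-r^{\rm p})(\cdot,0)\|_{H^3(I_k)}\le\Omega^C(1+X_2).
\]
We interpolate this with Equation~\eqref{eq:sup} on the interval $I_k$, whose length is of
order $k^{-2}$. The result is
\[
\|(r-r^{\rm p})(\cdot,0)\|_{H^2(I_k)}\le\Omega^C2^{-2k/9}(1+X_2).
\]

Put $R_m=\Omega^C\big(2^{-2k/9}(1+X_2)+\sum_{i<m}X_i\big)$. For $m=1,2$ and $t\in I_k$ we
have shown that
\begin{equation}
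\label{eq:Em}
\begin{aligned}
E_m(t)+c\int_{t_{k+1}}^t|D^m(\cdot,0)|^2
&\le E_m(t_{k+1})+C\int_{t_{k+1}}^tE_m+R_m^2\\
&\quad-(2m+1)\int_{t_{k+1}}^t\!\int_0^\infty\beta_t(P^m)^2 .
\end{aligned}
\end{equation}
Gr\"onwall's inequality gives $X_m\le C(\epsilon_m+R_m)$. Recall that
$\Omega^C=e^{O(\sqrt k)}$ and that $\frac29>\frac15>\frac16$. If we insert the bound for
$X_1$ into that for $X_2$, the term $X_2$ on the right side can be absorbed. We conclude that
\[
X_m\le C\epsilon_m,\qquad R_m=o(1)\,\epsilon_m\qquad(m=1,2).
\]

We now remove the constant. By Equation~\eqref{eq:Dm}, $D^m/\epsilon_m$ is an approximate
wave. Pair Equation~\eqref{eq:Dm} for $m-1$ with $\Phi_j$, $j=k,k+1$, and move $\A$ onto
$\Phi_j$. This gives
\[
|\langle D^m,\Phi_j\rangle|\le o(1)X_m+\Omega^C\sum_{i<m}X_i+e^{-ck^2}=o(1)\,\epsilon_m .
\]
We apply Proposition~\ref{prop:bilinear} with $W=\tilde W=D^m/\epsilon_m$ and $\zeta=\sech$.
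Together with Equation~\eqref{eq:beta}, it shows that the last term of
Equation~\eqref{eq:Em} is $o(1)\epsilon_m^2$ at $t=t_k$. Hence
$E_m(t_k)\le(2^{-1/3}+o(1))\epsilon_m^2\le\epsilon_m^2$. This proves
Equation~\eqref{eq:induct}, and with it $X_m\le C\epsilon_m$ for every step.

Finally we return to the variables $(h,u)$. Equation~\eqref{eq:hu} expresses their
$y$-derivatives through their $t$-derivatives, and it contains no derivative of $\alpha$. So
$\partial_t(h-h^{\rm p},u-u^{\rm p})$ is $O(2^{-k/6})$ in $H^1(0,\infty)$ during step $k$, and
hence in $L^\infty(0,\infty)$. By Equation~\eqref{eq:hu} again, the same $L^\infty$ bound
holds for $\partial_y(h-h^{\rm p},u-u^{\rm p})$. In particular $l_t=o(1)$ on $y=0$. In
$y\le0$, each characteristic starts either on the initial line, where the gradient is $o(1)$,
or, for $\partial_-$, on $y=0$. So Equation~\eqref{eq:lax} shows that the gradient of $(h,u)$
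is $o(1)$ on $y\le0$. The same is true of $(h^{\rm p},u^{\rm p})$ by
Proposition~\ref{prop:pump}(b).
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $k_0$ and let $n\ge k_0$. By the local theory of Section~\ref{sec:prelim}, the set
of controlled pairs is closed, and it contains a neighborhood of every pair for which the
conclusion of Proposition~\ref{prop:noshock} holds.

We first switch on the pumps. The pair $(0,0)$ is controlled, since its solution is zero. By
Equation~\eqref{eq:unseeded} and Proposition~\ref{prop:noshock}, the set of
$\Lambda\in[0,\Lambda_*]$ for which $(\Lambda,0)$ is controlled is open as well as closed. So
$(\Lambda_*,0)$ is controlled.

We next increase the seed. Put $d(\mu)=\|(W^{\Lambda_*,\mu}-W^{\Lambda_*,0})(T)\|$. Let
$[0,\mu_*]$ be the largest interval on which $(\Lambda_*,\mu)$ is controlled and
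$d(\mu)\le2^{-k_0}$. For $\mu$ in this interval, Proposition~\ref{prop:amplify} and
Equation~\eqref{eq:unseeded} give
\[
\sup_{I_k}\|W^{\Lambda_*,\mu}-W^{\rm p}\|\le C2^{-k}\qquad(k_0\le k\le n).
\]
In particular $\mu_*\le C2^{-n}$, and Proposition~\ref{prop:noshock} applies. So the pairs
$(\Lambda_*,\mu)$ remain controlled slightly beyond $\mu_*$, and maximality forces
$d(\mu_*)=2^{-k_0}$. By the intermediate value theorem, for every $\lambda\in[0,1]$ there is
$\mu\in[0,\mu_*]$ with $d(\mu)=\lambda2^{-k_0}$; for $\lambda=0$ we take $\mu=0$. Let
$W^{n,\lambda}$ be the corresponding solution.

It remains to check the modulus of continuity. Consider a function that is bounded by
$Ck^{34}e^{-\sqrt k}$ and has Lipschitz constant $Ck^{34}$. Its modulus is at most
\[
Ck^{34}\min\{\ell,e^{-\sqrt k}\}\le Ck^{-6}\varpi(\ell).
\]
This applies to each term of level $k$ in $\log\alpha^{(n)}$, and to the part of
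$(h^{\rm p},u^{\rm p})$ on $I_k\times[0,\infty)$. The sum of $k^{-6}$ over $k\ge k_0$ is
$o(1)$. The remaining parts of $(h,u)$ have Lipschitz constant $o(1)$, by
Propositions~\ref{prop:pump}(b) and~\ref{prop:noshock}. Hence
$(\alpha^{(n)}-1,h^{n,\lambda},u^{n,\lambda})$ is $o(1)$ and has the modulus $o(1)\varpi$,
uniformly in $n$ and $\lambda$. By finite speed of propagation it is supported in $|y|\le4T$.

Proposition~\ref{prop:criterion}, with $t^{(n)}=t_{n+1}$ and $d=2^{-k_0}$, now gives distinct
entropy solutions $U^\lambda$ on $[0,T]\times\R$ with a common datum. They are uniform limits
of smooth solutions. They equal $U_\circ$ for $|x|\ge LT$, where $L$ depends only on the gas.
The gradient of $(h^{n,\lambda},u^{n,\lambda})$ is at most $Ct^{-4}$ at time $t$, and it is
$o(1)$ at the initial time. These bounds pass to the limit. Finally we replace
$U^\lambda(t,x)$ by $U^\lambda(Tt,Tx)$. This is a solution on $[0,1]\times\R$, and its moduli
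of continuity are no larger, since $T<1$. For $k_0$ large in terms of $\varepsilon$,
properties (i)--(iii) hold.
\end{proof}

\end{document}
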